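\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{thmmain}{Theorem~\ref{thm:main}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\hg}{\mathfrak{g}}
\newcommand{\bdry}{\partial}
\newcommand{\hatP}{\widehat{P}}
\newcommand{\hatQ}{\widehat{Q}}
\newcommand{\hatF}{\widehat{F}}
\newcommand{\hatH}{\widehat{H}}

\begin{document}

\title{Heegaard genus and pairs of Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact, orientable $3$--manifold with torus boundary. We show that if two Dehn fillings of $X$, along slopes at distance at least $2$, have Heegaard genus at most $g\geq1$, then $X$ has Heegaard genus at most $Cg^2$ for a universal constant $C$. As a result, the slopes along which the genus collapses are at mutual distance $1$, and there are at most three of them. In application, we consider the conjecture of Baker, Gordon and Luecke that the Heegaard genus of a non-trivial surgery on a knot in $S^3$ bounds its tunnel number. We prove it, for every knot, with the possible exception of two consecutive integral slopes.
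\end{abstract}

\maketitle

\section{Introduction}

A Heegaard surface of a $3$--manifold $X$ with torus boundary remains one in each Dehn filling $X(\alpha)$, so the Heegaard genera satisfy $\hg(X(\alpha))\leq\hg(X)$. A single filling gives no inequality in the other direction, since knot exteriors in $S^3$ have arbitrarily large genus. In this paper we show that two fillings do, provided the distance $\Delta(\alpha,\beta)$ between their slopes is at least $2$. In section~\ref{sec:proof} we prove the following.

\begin{thm}\label{thm:main}
There is a constant $C$ with the following property. Let $X$ be a compact, connected, orientable $3$--manifold whose boundary is a torus, and let $\alpha,\beta$ be slopes with $\Delta(\alpha,\beta)\geq2$. If $X(\alpha)$ and $X(\beta)$ have Heegaard genus at most $g$, where $g\geq1$, then
\[ \hg(X)\leq Cg^2. \]
\end{thm}

Nothing else is assumed about $X$, the slopes, or the fillings.

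\begin{defn}\label{def:collapsing}
A slope $\alpha$ is {\em collapsing} if $\hg(X)>C(\hg(X(\alpha))+1)^2$.
\end{defn}

Collapsing slopes then obey the same rule as the cyclic slopes in the Cyclic Surgery Theorem \cite{cgls}.

\begin{cor}\label{cor:three}
Any two collapsing slopes of $X$ are at distance $1$. In particular, there are at most three.
\end{cor}

Baker, Gordon and Luecke conjecture that the tunnel number $t(K)$ of a knot $K\subset S^3$ is bounded by a universal function of the Heegaard genus of any non-trivial surgery $K(r)$ \cite[Section~1]{bgl1}. In section~\ref{sec:knots} we obtain this for all but two slopes.

\begin{cor}\label{cor:knots}
For every knot $K\subset S^3$, the inequality
\[ t(K)\leq C\,(\hg(K(r))+1)^2 \]
holds for all $r\in\mathbb{Q}$ with at most two exceptions. Any exception is an integer, and if there are two then they are consecutive.
\end{cor}

\begin{remark}
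The closest earlier result is that of \cite{bgl1}. It bounds $t(K)$ linearly in $\hg(K(r))$ when $K$ is hyperbolic, $r$ is non-integral, and $r$ is not the boundary slope of an essential surface of small complexity. Where it applies it is sharper than ours. It is proved by bounding the bridge number of the surgery-dual knot, and \cite{bgl2} shows that for integral surgeries no such bound exists. Theorem~\ref{thm:main} does not require either filling to be $S^3$. This is what allows us to reach integral surgeries, by comparing two of them with each other.
\end{remark}

\begin{remark}
For a fixed $X$, Moriah and Rubinstein \cite{mr} and Rieck and Sedgwick \cite{rs1,rs2} show that the genus drops by more than one for only finitely many slopes, and Futer and Purcell \cite{fp} give an explicit version for hyperbolic $X$. Rieck \cite{rieck} compares the Heegaard surfaces of two fillings of an anannular manifold, at distances beyond a threshold that grows with the two genera. Theorem~\ref{thm:main} has a weaker conclusion than these results, but its threshold is $2$ regardless of the genera.
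\end{remark}

\begin{remark}
We do not know whether Theorem~\ref{thm:main} holds at distance $1$. Thus we do not prove the full conjecture of \cite{bgl1}: it remains open whether the exceptions in Corollary~\ref{cor:knots} occur. We have not computed $C$.
\end{remark}

The proof intersects thin presentations of the two fillings. Rather than bound the number of vertices in the graphs of intersection, we use $O(g)$ edges as tunnels and collect the further edges that these generate. We show that in one of the two surfaces, the resulting subgraph has at most three components that fill up disks. This suffices to build a Heegaard splitting of $X$.

Several ingredients are adapted from earlier work. The sweepouts in section~\ref{sec:graphs} follow \cite{gabai,rubsch,rieck}. Lemma~\ref{lem:nesting} is a form of Scharlemann's no nesting lemma \cite{sch2}. Claims~\ref{clm:great}--\ref{clm:outer} follow the method of \cite[Sections~2.5 and~2.6]{cgls}, and Proposition~\ref{prop:cells} is related to Wu's theorem on $\bdry$--reducing fillings \cite{wu}. Lemma~\ref{lem:assemble} is in the spirit of \cite{schultens}.

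\section{Bounding Heegaard Genus}

\subsection{Slopes and fillings}
Throughout this section $X,\alpha,\beta,g$ are as in Theorem~\ref{thm:main}, $T=\bdry X$, and $\Delta=\Delta(\alpha,\beta)\geq2$. All constants implicit in $O(\cdot)$ are universal. Heegaard genus is additive under connected sum, and the theorem is clear for a solid torus. So we assume that $X$ is irreducible and $T$ is incompressible.

We write $Z|F$ for a manifold $Z$ cut along a surface $F$. If $\hatF$ is a closed surface in a filling of $X$, meeting the attached solid torus in meridian disks, we write $F=\hatF\cap X$.

\subsection{Tunnel numbers}
Let $Z$ be a compact, orientable $3$--manifold with no closed component. Define $t(Z)$ to be the least number of disjoint, properly embedded arcs in $Z$ whose exterior is a union of handlebodies. Thus $\hg(X)=t(X)+1$, and $t(S\times I)=1$ for a closed connected surface $S$.

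\begin{lemma}\label{lem:tunnels}
Let $F$ be a two-sided surface properly embedded in $Z$.
\begin{itemize}
\item[(1).] $t(Z)\leq t(Z|F)+b_1(F)$.
\item[(2).] If $Z$ is irreducible and $F$ is a union of disks, then $t(Z)=t(Z|F)$.
\end{itemize}
\end{lemma}

\begin{proof}
Reduce $F$ to disks by drilling out $b_1$ arcs from each bounded component and a spine from each closed component. Drill out tunnels for $Z|F$ too, with their endpoints slid off these disks. What remains is a union of handlebodies glued along disks, hence a union of handlebodies. The drilled graph slides to at most $t(Z|F)+b_1(F)$ arcs. This proves (1) and half of (2). The other half is additivity under boundary connected sum. It follows from the fact that the disks can be isotoped to meet a given Heegaard surface in one circle each \cite[Lemma~1.1]{cg}.
\end{proof}

\subsection{Heegaard splittings, thin position, and bridge position}\label{sec:thin}
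Let $M=X(\beta)$ and let $K$ be the core of the attached solid torus. Everything in this subsection and the next applies equally to $X(\alpha)$.

We use the multiple Heegaard splittings of $(M,K)$ of Hayashi and Shimokawa \cite{hs}, called {\em splittings} for short. A splitting is a finite set of disjoint, closed, connected, two-sided surfaces transverse to $K$, the {\em levels}, each designated {\em thick} or {\em thin}. They cut $M$ into compression bodies $V$, with $\bdry_+V$ a thick level and $\bdry_-V$ a union of thin levels. Each $K\cap V$ is a trivial collection of arcs, vertical or parallel into $\bdry_+V$. We allow $V$ to be a ball and $\bdry_-V$ to contain spheres. The thin levels cut $M$ into {\em layers}, and each layer is divided by its thick level $\hatH$ into an {\em upper} and a {\em lower} side. An {\em upper curve} of $H$ is an essential simple closed curve in $H$ that bounds a disk in the upper side, disjoint from $K$. {\em Lower curves} are defined likewise.

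Set $j(V)=\frac12(\chi(\bdry_-V)-\chi(\bdry_+V))$. The {\em index} of the splitting is $j=\sum_V j(V)$. Form the connected graph with a vertex for each $V$ and an edge for each level. The vertex $V$ has valence at most $j(V)+2$, so $j\geq-2$. If no $V$ is a ball, then every $j(V)\geq0$ and at most $j+2$ vertices have valence one. In that case $j(V)=0$ only for products and solid tori, so
\begin{equation}\label{eq:nonproduct}
\text{at most $2j+2$ of the compression bodies are not products.}
\end{equation}

The two sides of $H$ in $X$ are compression bodies rel boundary in the sense of Casson and Gordon. We use the following consequence of \cite[Lemma~1.1]{cg} for Heegaard splittings of this kind.
\begin{itemize}
\item[(CG)] If the splitting surface has both upper and lower curves, and every upper curve meets every lower curve, then the negative boundaries are incompressible in the union of the two sides.
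\end{itemize}

Call a splitting {\em degenerate} if $K$ meets just one level, in just two points.

\begin{lemma}\label{lem:thin}
There is a splitting of $(M,K)$ such that:
\begin{itemize}
\item[(1).] every level has genus at most $g$, and $j\leq2g-2$;
\item[(2).] every thin level meets $X$ in an incompressible, $\bdry$--incompressible surface that is not a sphere;
\item[(3).] every thick level has upper and lower curves, and each upper curve meets each lower curve; and
\item[(4).] unless the splitting is degenerate, no thick level has disjoint $\bdry$--compressing disks in its two sides.
\end{itemize}
\end{lemma}

\begin{proof}
Put $K$ in bridge position with respect to a genus $g$ Heegaard surface. Perform the standard thinning moves \cite{st,hs} for as long as possible:
\begin{itemize}
\item untelescope a thick level along disjoint upper and lower curves;
\item cancel an upper and a lower bridge whose bridge disks meet only in one point of $K$;
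\item delete a thick and a thin level cobounding a product in which $K$ is vertical;
\item delete a thin sphere bounding a ball that meets $K$ in at most one trivial arc, together with all levels in that ball.
\end{itemize}
Each move lowers the lexicographic complexity of the thick levels, so the process stops. No move raises the genus of a level. The first three preserve $j$. The last does not raise it, because the capped-off ball carries a splitting of index at least $-2$. This gives (1).

A side with no compressing disk is a product with vertical arcs, or a ball containing at most one arc. As $T$ is incompressible, in either case one of the last two moves would apply. So (3) holds. By (CG) the thin levels are incompressible in the layers, and hence in $X$. None is a sphere or a $\bdry$--parallel annulus in $X$. Since $X$ is irreducible and $T$ is a torus, (2) follows.

A $\bdry$--compressing disk of a thick level $H$ meets $H$ in an arc $\gamma$ joining two components of $\bdry H$. The frontier $c(\gamma)$ of a neighborhood in $H$ of $\gamma$ and these two components is an upper or lower curve, according to the side of the disk. Given disjoint such disks in opposite sides, their arcs meet a common component of $\bdry H$, by (3). If there is exactly one such component, the second move applies. If there are two, the splitting is degenerate.
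\end{proof}

Fix such a splitting. Given a thick level $\hatH$ that meets $K$, let $\hatQ$ be the union of $\hatH$ and all the thin levels.

\begin{lemma}\label{lem:nesting}
If an essential curve $c$ of $Q$ bounds a disk in $X$ transverse to $Q$, then $c$ is an upper or lower curve of $H$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:thin}(2), $c\subset H$, and we may assume that the disk meets $Q$ only in essential curves of $H$. Suppose the lemma fails. Among these curves, including $c$, let $c'$ be innermost in the disk subject to being neither upper nor lower. Let $\Pi$ be the planar piece of the disk just inside $c'$. The other components of $\bdry\Pi$ are disjoint upper or lower curves, and there is at least one. By Lemma~\ref{lem:thin}(3) we may suppose they are all upper. If $\Pi$ lay in the upper side, $c'$ would be an upper curve by Dehn's Lemma. So $\Pi$ lies in the lower side.

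Enlarge the lower side, in $X$, by a collar of $H$ and $2$--handles along these upper curves, and cap off any spheres. The Heegaard splitting of this manifold by $H$ satisfies the hypothesis of (CG). But $c'$ bounds a disk in this manifold, and it is essential in the new boundary because it is not an upper curve. This is a contradiction.
\end{proof}

\subsection{Tame levels}
Let $\hatH$ and $\hatQ$ be as above, and let $W_H$ be the layer containing $\hatH$.

\begin{defn}\label{def:tame}
The level $\hatH$ is {\em tame} if $X=N\cup_\Sigma Y$, where $N$ is a connected submanifold containing $T$ and $\Sigma=N\cap Y$ is a closed surface transverse to $Q$, such that:
\begin{itemize}
\item[(T1)] $\Sigma$ contains no sphere and has total genus $O(g)$, and
\[ t(X)\leq t(Y)+O(g),\qquad t(X\cap W_H)\leq t(Y\cap W_H)+O(g); \]
\item[(T2)] $t(Y\cap X')=t(X')$ for each component $X'$ of $X|Q$;
\item[(T3)] no curve of $\Sigma\cap Q$ bounds a disk in $\Sigma$ or in $Q\cap Y$; and
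\item[(T4)] at most three components of $\hatQ\cap N(\beta)$ are disks.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:assemble}
Suppose $\hatH$ is tame. Let $W$ be $M$ or $W_H$, and let $\hatF$ be a union of components of $\hatQ$ in the interior of $W$. Let $h$ be the total genus of $\hatF\cup\bdry W$. Let $r$ be the sum of the ranks of the fundamental groups of those components of $W|\hatF$ that meet $Y$. Set $Z=Y\cap W$ and $F'=Y\cap\hatF$. Then
\[ t(Z)\leq 2\,t(Z|F')+r+O(g+h). \]
\end{lemma}

\begin{proof}
Call the components of $Z|F'$ {\em pieces}. The boundary of a piece is a union of {\em patches}, each lying in $\Sigma$ or in a level. By (T3), every patch has $\chi\leq0$. By (T1), only $O(g)$ patches in $\Sigma$ are not annuli. By (T4), $\chi(Y\cap(\hatF\cup\bdry W))\geq-2h-3$. So the non-annular patches in levels have number, and total first Betti number, $O(h+1)$.

A piece is {\em flat} if it is a solid torus whose patches are all longitudinal annuli. We bound the number $n$ of pieces that are not flat. At most $t(Z|F')$ pieces are not handlebodies, and $O(g+h)$ have a non-annular patch. Any other non-flat piece $U$ is a solid torus whose patches are annuli with parallel, non-longitudinal cores. So $\pi_1(U)$ modulo this core is a non-trivial cyclic group. If $U$ lies in the component $V$ of $W|\hatF$, its frontier in $V$ consists of some of these annuli. Hence $\pi_1(V)$ surjects onto the free product of these cyclic groups, taken over all such $U\subset V$. By Grushko's Theorem there are at most $r$ such pieces altogether. Thus
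\[ n\leq t(Z|F')+r+O(g+h). \]

Let $G$ be the graph with a vertex for each piece and an edge for each component of $F'$. The natural map $H_1(Z)\to H_1(G)$ is onto. By Mayer--Vietoris, the kernel of $H_1(Z)\to H_1(W)$ lies in the image of $H_1(\Sigma\cap W)$. The map $\Sigma\cap W\to G$ factors through the graph dual to the curves $\Sigma\cap\hatF$, whose first Betti number is at most the total genus of $\Sigma$. Since $b_1(W)\leq2g$, we get $b_1(G)=O(g)$.

Choose a spanning forest of $G$ in which each tree either contains exactly one non-flat piece or spans a component of $G$ having none. Reglue along the edges of the forest, starting at the non-flat piece of each tree if it has one. Each step attaches a solid torus along a longitudinal annulus, so $t$ does not increase. At most $n+b_1(G)$ components of $F'$ remain. Lemma~\ref{lem:tunnels}(1) now gives
$t(Z)\leq t(Z|F')+n+b_1(G)+O(h+1)$.
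\end{proof}

\begin{prop}\label{prop:tame}
If every thick level that meets $K$ is tame, then $t(X)=O(g^2)$.
\end{prop}

\begin{proof}
We first treat a single layer. Each side of a thick level, in $X$, can be cut along disks into handlebodies and at most $g$ products over closed surfaces. So it has $t\leq g$. If $\hatH$ meets $K$, apply Lemma~\ref{lem:assemble} with $W=W_H$ and $\hatF=\hatH$. Here $h\leq3g$ and $r\leq4g$, and $t(Z|F')\leq2g$ by (T2). With (T1) this gives
\begin{equation}\label{eq:layer}
t(Y\cap W_H)=O(g)\quad\text{and}\quad t(X\cap W_H)=O(g).
\end{equation}
For a layer disjoint from $K$, the second bound follows from Lemma~\ref{lem:tunnels}(1).

Now fix one thick level $\hatH$ meeting $K$, together with its $N$, $Y$ and $\Sigma$. Call a level {\em exceptional} if it contains a disk component of $\hatQ\cap N(\beta)$. There are at most three. By (T3), every thin sphere that meets $Y$ is exceptional, and $\Sigma$ meets each non-exceptional thin level in curves essential in that level.

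Cut $M$ along all thin spheres and cap off with balls. Let $M_1,\dots,M_c$ be the components that meet $Y$. Each meets $K$, and hence $\Sigma$. So each contains a component of $\Sigma$ or is adjacent to an exceptional sphere, and $c=O(g)$. Each component of the capped manifold inherits a splitting. Capping both sides of a sphere lowers the total index by $2$ and creates at most one new component. So the indices $j_i\geq-2$ of the $M_i$ satisfy $\sum(j_i+2)\leq j+2\leq2g$. If a compression body of $M_i$ is a ball, then $M_i$ has only one layer. Otherwise \eqref{eq:nonproduct} applies. In all, $O(g)$ layers of the $M_i$ are not products after capping.

Declare the following layers of the $M_i$ to be {\em special}:
\begin{itemize}
\item $W_H$, and those that are not products after capping;
\item those adjacent to an exceptional thin level;
\item those containing a non-annular component of $\Sigma$ cut along the thin levels;
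\item for each component of $\Sigma$, one layer that meets it.
\end{itemize}
There are $O(g)$ special layers, and each $M_i$ contains one. Let $\hatF$ consist of the thin spheres and the thin levels adjacent to special layers. Its total genus is $h=O(g^2)$.

Let $V$ be a component of $M|\hatF$ that meets $Y$. If $V$ is a special layer, then $\pi_1(V)$ has rank at most $2g$, and $t(Y\cap V)=O(g)$ by \eqref{eq:layer} and (T2). Otherwise $V$ is a product $S\times I$, where $S$ is a component of $\hatF$ of positive genus, with some balls disjoint from $Y$ removed. In this case $\Sigma\cap V$ is a union of incompressible annuli in $S\times I$. Each is vertical or $\bdry$--parallel. So the components of $Y\cap V$ are handlebodies, apart from at most one copy of $S\times I$, and $t(Y\cap V)\leq1$.

Hence $r$ and $t(Y|F')$ are $O(g^2)$. Lemma~\ref{lem:assemble} with $W=M$, together with (T1), finishes the proof.
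\end{proof}

\subsection{Graphs of intersection}\label{sec:graphs}
Take splittings of $X(\alpha)$ and $X(\beta)$ as in Lemma~\ref{lem:thin}, and assume that neither is degenerate. In each, choose a thick level meeting the core. Let $\hatP\subset X(\alpha)$ and $\hatQ\subset X(\beta)$ be the unions of these levels with the thin levels. Orient them, and let $p=|\bdry P|$ and $q=|\bdry Q|$.

We always take $\bdry P$ and $\bdry Q$ to meet minimally. We allow $P$ and $Q$ at most two points of tangency, each a center, saddle or cusp in the interior of $X$. An {\em edge} is a component of $P\cap Q$ that meets $T$. It is {\em singular} if it contains a tangency, and otherwise it is an arc. The edges form graphs $G_P\subset\hatP$ and $G_Q\subset\hatQ$ whose vertices are the disks capping off $\bdry P$ and $\bdry Q$. Each end of an edge in one graph is {\em labeled} by the corresponding vertex of the other. Thus the $q$ labels occur in cyclic order $\Delta$ times around each vertex of $G_P$. Two vertices of a graph are {\em parallel} if their boundaries are coherently oriented on $T$, and {\em anti-parallel} otherwise. The {\em Parity Rule} says that an arc joins parallel vertices in exactly one of the two graphs.

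The {\em faces} of $G_P$ are the components of the complement of the edges in $P$. A face is {\em clean} if it is a disk whose closure contains no tangency. The same terms apply to $G_Q$.

\begin{defn}
Let $E$ be a set of edges. Let $P_E$ be the union of a regular neighborhood of $\bdry P\cup E$ in $P$ with all disk components of its complement. Let $\hatP_E$ be $P_E$ together with the vertices. Define $Q_E$ and $\hatQ_E$ likewise.
\begin{itemize}
\item $E$ is {\em full} if it contains every edge that lies in $P_E$ or in $Q_E$.
\item $E$ is {\em $k$--generated} if it can be ordered so that, with at most $k$ exceptions, each edge is an arc occurring exactly once on some clean face of $G_P$ or $G_Q$ whose other edges are earlier members of $E$.
\end{itemize}
A set of vertices of $G_Q$ is {\em dense} if every run of vertices that is consecutive on $T$ and avoids the set has fewer than $q/4$ members. The definition for $G_P$ is the same with $p$ in place of $q$.
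\end{defn}

\begin{prop}\label{prop:position}
The surfaces $P$ and $Q$ can be positioned so that there is a full set $E$ of edges with the following properties, each of which also holds with $P$ and $Q$ interchanged.
\begin{itemize}
\item[(a).] $E$ contains all edges at a dense set of vertices of $G_P$.
\item[(b).] $E$ is $O(g)$--generated.
\item[(c).] If an arc of $P\cap Q$, or a circle of $P\cap Q$ that is essential in $Q$, cuts off a disk from $P$, then that disk contains a tangency.
\item[(d).] $Q_E$ contains an upper curve if and only if it contains a lower curve.
\end{itemize}
\end{prop}

\begin{proof}
Each side of a thick level, in $X$, has a spine consisting of its negative boundary and a non-empty set of arcs. Sweep each of the two chosen thick levels from its lower spine to its upper spine, keeping the thin levels fixed. This gives families $P_s$ and $Q_t$, which we put in general position as in \cite{rubsch,rieck}.

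Choose two points on an arc of the lower spine of $Q$ that lie on no spine of $P$ and on no common $P_s$. For small $t$, the surface $Q_t$ has a lower curve near each of them, and each $P_s$ misses one of these two curves. The same holds at the other three spines. So we may restrict $(s,t)$ to a compact square with the following property. Near its bottom side $Q_t$ has a lower curve disjoint from $P_s$, and near its top side an upper curve disjoint from $P_s$. The same is true of $P_s$ near the left and right sides. The points of non-transversality form a finite graph of valence at most four that divides the square into {\em regions}. At each point there are at most two tangencies.

A component of $P$ with $b\geq1$ boundary components carries at most $6g+3b$ disjoint, non-isotopic essential arcs. So in a region, the average vertex of $G_P$ meets $O(g)$ isotopy classes of essential arcs of $P\cap Q$. If $p\geq16$, divide the vertices into $16$ runs of nearly equal length, and in each run {\em mark} a vertex meeting the fewest classes. If $p<16$, mark them all. The marked set is dense, has at most $16$ members, and meets $O(g)$ classes. Do the same for $G_Q$. At a point $w$ of the square, a vertex is marked if it is marked for some region whose closure contains $w$.

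Let $E(w)$ be the smallest full set containing the edges at marked vertices, the singular edges, and the arcs that are $\bdry$--parallel in $P$ or $Q$. If $w'$ is close to $w$, each edge of these three kinds at $w'$ lies close to an edge of $E(w)$. Identifying nearby surfaces, we therefore have
\begin{equation}\label{eq:semi}
P_{E(w')}\subset P_{E(w)}\quad\text{and}\quad Q_{E(w')}\subset Q_{E(w)}.
\end{equation}

A {\em witness} at $w$ is a disk in $P$ that contains no tangency, is cut off by an arc or circle $\gamma$ of $P\cap Q$ essential in $Q$, and whose interior meets $Q$ only in circles inessential in $Q$. Removing these circles gives a compressing or $\bdry$--compressing disk for $Q$. So $\gamma$ lies in the thick level, and the witness is {\em upper} or {\em lower} according to the side on which it leaves $\gamma$. If $\gamma$ is a circle, it is an upper or lower curve disjoint from $Q_{E(w)}$. If $\gamma$ is an arc, then $\gamma\in E(w)$, and $c(\gamma)$ is an upper or lower curve contained in $Q_{E(w)}$.

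Say $w$ is {\em high} if it has an upper witness, or if $Q_{E(w)}$ contains an upper curve but no lower curve. Define {\em low} symmetrically.

\begin{claim}
No high point is in the closure of the set of low points, and vice versa.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:thin}(3) and (4), there cannot be both an upper and a lower witness at one point. An upper witness is also incompatible with $Q_{E(w)}$ containing a lower curve but no upper curve: if $\gamma$ is an arc then $c(\gamma)\subset Q_{E(w)}$, and if it is a circle then it misses the lower curve. So no point is both high and low.

Suppose $w$ is high and is a limit of low points $w'$. Witnesses persist under small perturbations, so $w$ has no upper witness. Thus $Q_{E(w)}$ contains an upper curve and no lower curve. By \eqref{eq:semi}, $Q_{E(w')}$ contains no lower curve, so $w'$ has a lower witness bounded by a circle $\gamma$. This circle lies close to a single component of $P\cap Q$ at $w$. Hence it is contained in $Q_{E(w)}$ or disjoint from it. The first is impossible as $\gamma$ is a lower curve, and the second contradicts Lemma~\ref{lem:thin}(3).
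\end{proof}

A lower curve disjoint from $P$ may be taken disjoint from $Q_{E(w)}$ and from the curves given by witnesses. So no point near the bottom side is high, and similarly no point near the top side is low. By the Claim there are disjoint open sets, one containing the high points and the top side, the other the low points and the bottom side. Their complement is a closed set that separates top from bottom and consists of points neither high nor low. Interchanging $P$ and $Q$ gives a closed set that separates left from right. Two such sets must meet. Let $w$ be a common point and set $E=E(w)$.

Properties (a) and (d) hold by construction. An outermost $\bdry$--parallel arc in $P$ joins distinct vertices of $G_Q$, by the Parity Rule, and so is essential in $Q$. Hence a disk violating (c) would contain a witness.

It remains to prove (b). There are at most two singular edges. Puncture $P$ at the tangencies. By (c), no arc of $P\cap Q$ is $\bdry$--parallel in the punctured surface. The arcs at marked vertices of $G_P$ and the arcs that are $\bdry$--parallel in $P$ fall into $O(g)$ parallelism classes there. Successive edges in a class cobound clean bigons, so one edge generates the class. The same holds in $Q$.

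We reach $E$ from these edges by repeatedly adding the edges that lie in a complementary disk of the current graph in $P$ or $Q$. The faces in such a disk are arranged in a tree. Working in from the leaves, each new edge is the last missing edge of some face. It counts as an exception only if that face is not clean. At most sixteen disk faces are not clean, and each is used at most once.
\end{proof}

Fix this position and this $E$. By (d) and Lemma~\ref{lem:thin}(3), all upper and lower curves in $Q_E$ lie in a single component of $Q_E$, and none of them is a component of the frontier of $Q_E$.

\begin{defn}
A {\em cell} of $G_Q$ is a disk component of $\hatQ_E$ that contains no tangency and no upper or lower curve. Cells of $G_P$ are defined in the same way.
\end{defn}

All but at most three disk components of $\hatQ_E$ are cells. By Lemma~\ref{lem:nesting}, if $\Phi$ is a cell then no essential curve of $\Phi\cap X$ bounds a disk in $X$ transverse to $Q$.

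\subsection{Combinatorics}

\begin{prop}\label{prop:cells}
At least one of $G_P$ and $G_Q$ has no cell.
\end{prop}

\begin{proof}
Suppose $\Psi$ is a cell of $G_P$ and $\Phi$ is a cell of $G_Q$. We write $y\in\Psi$ and $x\in\Phi$ for their vertices. The situation is symmetric, so each claim below also holds with $\Psi$ and $\Phi$ interchanged.

Call an edge that is not in $E$ a {\em ghost}. A ghost leaves its vertex of $\Psi$ and runs directly to $\bdry\Psi$. An edge of $E$ with one label in $\Phi$ has its other label in $\Phi$ too. Let $\Gamma$ be the graph in $\Psi$ formed by these edges. For $x\in\Phi$, an {\em $x$--cycle} is an oriented cycle in $\Gamma$, through distinct parallel vertices, in which each edge has the label $x$ at its tail. It is {\em great} if all vertices in the disk it bounds in $\Psi$ are parallel.

\begin{claim}\label{clm:great}
There is no great $x$--cycle for any $x\in\Phi$.
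\end{claim}

\begin{proof}
Otherwise take one, $\sigma$, whose disk $f$ is minimal among great cycles for all labels in $\Phi$. At each vertex of $\sigma$, take the first end of $\Gamma$ after the tail, moving into $f$. These ends all have the same label $x'$. Choose an $x'$--end at each vertex inside $f$ as well. Following the corresponding edges gives a great $x'$--cycle in $f$, which must be $\sigma$ reversed. So no edge of $\Gamma$ enters $f$ from $\sigma$. Any vertices inside $f$ would then carry a smaller great cycle, so there are none.

Thus $\sigma$ is a Scharlemann cycle of $\Gamma$. Its length $n$ is at least $2$, by Proposition~\ref{prop:position}(c). Its corners all run in the same direction over the part of the solid torus of $X(\beta)$ between $x$ and $x'$. Remove any circles of intersection of $f$ with $\Phi$. Then a neighborhood of $\Phi$, this $1$--handle, and $f$ is a punctured lens space of order $n$.

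Let $Z_0$ be a regular neighborhood of $T\cup((\Psi\cup\Phi)\cap X)$ in $X$. Then $Z_0(\beta)$ has a lens space summand. Cut $Z_0$ along spheres and disks, capping off the spheres, to obtain an irreducible, $\bdry$--irreducible manifold $Z$ containing $T$. No punctured lens space embeds in $X$, so the summand belongs to $Z(\beta)$.

The surface $\Psi\cap X$ extends by a collar to a properly embedded planar surface in $Z_0$ with exactly one boundary component off $T$. It is incompressible, as $\Psi$ is a cell, and hence $\pi_1$--injective. Surger and $\bdry$--compress it off the spheres and disks, retaining a component that meets $T$. The result is a $\pi_1$--injective planar surface in $Z$ with exactly one boundary component off $T$. That component is essential in $\bdry Z$ and bounds a disk in $Z(\alpha)$.

So $Z(\alpha)$ is $\bdry$--reducible. Also $Z(\beta)$ is reducible, since it has non-empty boundary and a lens space summand. Scharlemann \cite{sch1} shows that if a knot in a $\bdry$--reducible manifold has irreducible, $\bdry$--irreducible exterior and a non-trivial surgery is reducible, then the knot is cabled and the surgery slope is that of the cabling annulus. Hence $\Delta=1$, a contradiction.
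\end{proof}

\begin{claim}\label{clm:special}
For each $y\in\Psi$ there is an $x\in\Phi$ such that each of the $\Delta$ edges with label $x$ at $y$ is a ghost or joins $y$ to a parallel vertex.
\end{claim}

\begin{proof}
Otherwise, by the Parity Rule, we can choose at each $x\in\Phi$ an edge of $E$ with label $y$ that leads to a parallel vertex of $\Phi$. The chosen edges contain $y$--cycles. Take an innermost one. Each vertex inside it is joined to it by chosen edges, so it is great. This contradicts Claim~\ref{clm:great} for $\Phi$.
\end{proof}

\begin{claim}\label{clm:outer}
Every vertex of $\Phi$ is incident to a ghost.
\end{claim}

\begin{proof}
Collapse $\bdry\Psi$ to a new vertex $\infty$. In the resulting sphere, let $\Lambda$ be the graph formed by the edges of $\Gamma$ that join parallel vertices and the ghosts with label in $\Phi$. For a component $A$ of $\Lambda-\infty$, let $A^+$ be $A$ together with its ghosts, and with $\infty$ if it has any ghosts. Choose $A$, and a face $U$ of $A^+$ whose closure contains $\infty$, so that $U$ contains as many vertices as possible. Then $U$ contains every vertex of $\Psi$ not in $A$. Indeed, a component $A'$ lying in another face would have a face containing both $U$ and $A$.

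Root the block tree of $A^+$ at $\infty$ if $\infty\in A^+$, and take an end block $B$. We regard a loop as a block. There is a vertex $v_0$ of $B$ such that every other vertex $v$ of $B$ is different from $\infty$ and is not a cut vertex of $A^+$. Such a $v$ has at most one corner in $U$. By Claim~\ref{clm:special}, $\Lambda$ has $\Delta\geq2$ ends at $v$ with a common label, so this corner contains no label twice. Hence for each $z\in\Phi$ some end at $v$ with label $z$ does not point into $U$. The anti-parallel vertices all lie in $U$, so the edge at this end belongs to $\Lambda$, and therefore to $B$.

Suppose $v_0\neq\infty$, so that $B$ contains no ghost. Let $z$ be the label of an end of $B$ at $v_0$. Every vertex of $B$ then has an end of $B$ labeled $z$, and following these edges gives a $z$--cycle. The disk it bounds in $\Psi$ misses $U$, so it is great, a contradiction. Thus $v_0=\infty$. The same argument now gives a great $z$--cycle for any $z\in\Phi$ that does not label a ghost of $B$. So every $z\in\Phi$ labels a ghost.
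\end{proof}

By Claim~\ref{clm:outer} and symmetry, all vertices of $\Psi$ lie on the outer face of the connected graph formed by the edges of $E$ in $\Psi$. We now use all these edges, whatever their labels. No cycle of them encloses a vertex. So there are no loops, by Proposition~\ref{prop:position}(c), and edges with the same endpoints form a family of consecutive parallel edges. The same holds in $\Phi$. Amalgamating the families gives a simple outerplanar graph, which has at least one edge by Proposition~\ref{prop:position}(a). Such a graph has a vertex of valence at most two that is not a cut vertex. Call it an {\em ear}.

\begin{claim}\label{clm:ear}
An ear $y$ of $\Psi$ is joined by edges of $E$ only to parallel vertices, and every label occurs at $y$ on an edge of $E$.
\end{claim}

\begin{proof}
Going around $y$ we meet families $F_1$ and $F_2$, the second possibly empty, and then one run of $m$ ghosts. By Proposition~\ref{prop:position}(a), $m<q/4$. Number the labels cyclically by $\mathbb{Z}/q$. A family leading to a parallel vertex is a {\em reflection}: its edge with label $x$ at $y$ has label $a-x$ at the other end, for a constant $a$. A family leading to an anti-parallel vertex is a {\em translation}, with $x+k$ in place of $a-x$. Two constraints hold.
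\begin{itemize}
\item[(i)] Some $x\in\Phi$ does not occur at $y$ in any translation. This is Claim~\ref{clm:special}.
\item[(ii)] If $x\in\Phi$, then $x$ and $a-x$ do not both occur at $y$ in a reflection with constant $a$. For otherwise the two edges would form a great $x$--cycle.
\end{itemize}
So each family has fewer than $q$ edges, say $|F_i|=q-m_i$ with $m_i\geq1$. As $|F_1|+|F_2|+m=\Delta q$, we get $\Delta=2$ and $m_1+m_2=m$. Choose the numbering so that the labels at $y$ are $1,2,\dots,q-m_1$ in $F_1$ and $0,-1,\dots,1-(q-m_2)$ in $F_2$. The labels missing from $F_1$ and $F_2$ are then
\[ I_1=\{1-m_1,\dots,0\}\quad\text{and}\quad I_2=\{1,\dots,m_2\}. \]
These are disjoint, so every label occurs in $F_1$ or $F_2$. By (i) the two families are not both translations. It remains to exclude the case, up to symmetry, in which $F_1$ is a reflection and $F_2$ is a translation.

By (ii), if $x\in\Phi-I_1$ then $a-x\in\Phi\cap I_1$. By (i), some $x\in\Phi$ lies in $I_2$. Hence $\Phi\cap I_1\neq\emptyset$, and we may take $2-m_1\leq a\leq m_2$. Since every label of $\Phi$ lies in $I_1\cup(a-I_1)$, all labels of $\Phi$ are represented by integers in $(-m,m)$. Let $z$ be the least of these integers. Then $z\leq0$, so $z$ occurs at $y$ in $F_2$, and $z+k\in\Phi$. We may therefore take $0\leq k<2m$. As $\Phi$ has no loops, $k>0$.

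Now $-3m<z-k<0$ and $3m+m_2<q$, so $z-k$ also occurs at $y$ in $F_2$. The other end of that edge has the label $z\in\Phi$. Hence $z-k$ is congruent modulo $q$ to an integer in $[z,m)$. But every such integer exceeds $z-k$ by a positive amount less than $4m<q$. This contradiction proves the claim.
\end{proof}

By Claim~\ref{clm:ear} and the Parity Rule, every vertex of $\Phi$ is joined by an edge of $E$ to an anti-parallel vertex. This contradicts Claim~\ref{clm:ear} applied to an ear of $\Phi$, and finishes the proof of Proposition~\ref{prop:cells}.
\end{proof}

\subsection{Proof of main theorem}\label{sec:proof}

\begin{lemma}\label{lem:nocell}
If $G_Q$ has no cell, then the thick level of $\hatQ$ is tame.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:position}(c), the interiors of the clean faces in $P_E$ meet $Q$ only in circles inessential in $Q$. By innermost disk surgery, replace these faces with disjoint disks that have the same boundaries and whose interiors miss $Q$. Let $N$ be a regular neighborhood in $X$ of the union of $T$, $Q_E$, and these disks. Let $Y$ be the closure of its complement and $\Sigma=N\cap Y$. Then $Q\cap N$ is isotopic to $Q_E$, and (T4) holds because there is no cell.

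The curves of $\Sigma\cap Q$ form the frontier of $Q_E$. By the definition of $Q_E$, none bounds a disk in $Q$. If one bounded a disk in $\Sigma$, an innermost such disk would compress $Q$. But the thin levels are incompressible, and no frontier curve is upper or lower. This proves (T3). In particular, any sphere in $\Sigma$ misses $Q$. It bounds a ball of $Y$, which we add to $N$.

For each component $X'$ of $X|Q$, the manifold $Y\cap X'$ is obtained from $X'$ by cutting along disks and discarding balls. Since $X'$ is irreducible, Lemma~\ref{lem:tunnels}(2) gives (T2).

Finally, build $N$ from a collar of $T$ by adding the edges of $E$ in the order given by Proposition~\ref{prop:position}(b). Each of the $O(g)$ exceptional edges contributes a bounded number of $1$--handles. Every other edge is added together with the clean face that accounts for it, and the two handles cancel. The remaining faces are $2$--handles. So $\Sigma$ has total genus $O(g)$, and $Y$ is obtained from $X$ by drilling $O(g)$ tunnels and cutting along disks. Hence $t(X)\leq t(Y)+O(g)$.

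The same description applies within $X\cap W_H$. The only difference is that edges and faces on thin levels now lie in the boundary. Removing these changes nothing, and removing a face of $G_P$ that accounts for such an edge is a cut along a disk. This gives the rest of (T1).
\end{proof}

\begin{thmmain}
There is a constant $C$ with the following property. Let $X$ be a compact, connected, orientable $3$--manifold whose boundary is a torus, and let $\alpha,\beta$ be slopes with $\Delta(\alpha,\beta)\geq2$. If $X(\alpha)$ and $X(\beta)$ have Heegaard genus at most $g$, where $g\geq1$, then $\hg(X)\leq Cg^2$.
\end{thmmain}

\begin{proof}
Take splittings of the two fillings as in Lemma~\ref{lem:thin}. If one is degenerate, its unique thick level meeting the core is tame, with $N$ a collar of $T$.

Suppose neither is degenerate, and choose in each a thick level meeting the core. By Propositions~\ref{prop:position} and~\ref{prop:cells} and Lemma~\ref{lem:nocell}, one of the two is tame. Thus if some such level in $X(\beta)$ is not tame, then every such level in $X(\alpha)$ is tame.

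In all cases Proposition~\ref{prop:tame} applies to one of the two splittings. Therefore $\hg(X)=t(X)+1=O(g^2)$.
\end{proof}

\section{Application to Collapsing Slopes and Knots in $S^3$}\label{sec:knots}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
Let $\alpha$ and $\beta$ be collapsing slopes, and set
\[ g=1+\max\{\hg(X(\alpha)),\hg(X(\beta))\}. \]
Then $\hg(X)>Cg^2$, so $\Delta(\alpha,\beta)\leq1$ by Theorem~\ref{thm:main}. A torus carries at most three slopes at mutual distance $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
Let $X$ be the exterior of $K$, so that $\hg(X)=t(K)+1$. If the inequality fails for $r$, then $r$ is collapsing. So is the meridian, because $\hg(S^3)=0$. By Corollary~\ref{cor:three}, $r$ is at distance $1$ from the meridian and hence is an integer. Any two such integers are at distance $1$ from each other, and so are consecutive.
\end{proof}

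\begin{remark}
The examples of \cite{bgl2} show that one integral surgery of genus $2$ puts no bound on the genus $2$ bridge number of the surgery-dual. Corollary~\ref{cor:knots} shows that a counterexample to the tunnel number conjecture would have to be isolated among the surgeries on each knot. If knots $K_i$ have $t(K_i)\to\infty$ and surgeries $K_i(n_i)$ of bounded genus, then $n_i$ is eventually an integer, and $\hg(K_i(r_i))\to\infty$ for every choice of rational slopes $r_i\notin\{n_i-1,n_i,n_i+1\}$.
\end{remark}

\end{document}
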